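\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\bs}{\mathbf s}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\CC}{CC}
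\let\ge=\geqslant
\let\le=\leqslant

\begin{document}

\title[Deformation Spaces of Hyperbolic Lattices]
{Ends of Convex Cocompact Manifolds and Deformation Spaces of Uniform Hyperbolic Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every $k\ge3$ we construct a closed hyperbolic $k$-manifold that is homotopy equivalent to infinitely many pairwise non-homeomorphic convex cocompact hyperbolic $(k+2)$-manifolds.
We deduce that the convex cocompact representations of a uniform lattice of $\SO(k,1)$ in $\SO(k+2,1)$ can form infinitely many connected components.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with convex cocompact hyperbolic manifolds whose fundamental group is prescribed.
A complete hyperbolic manifold is convex cocompact if its group of deck transformations acts cocompactly on a non-empty closed convex subset of hyperbolic space.
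We treat the case in which the prescribed group~$\Ga$ is the fundamental group of a closed hyperbolic manifold~$N$ of dimension $k\ge3$.
Our manifolds have dimension $k+2$; other dimensions are discussed in a remark at the end.

Such a group~$\Ga$ is subject to several finiteness theorems.
Its outer automorphism group is finite, and it does not split over a virtually cyclic subgroup.
Hence its discrete faithful actions on~$\HH^d$ form a compact set modulo conjugation, see~\cite[Section~10]{Be2} and~\cite{Ka}.
Belegradek proved that only finitely many hyperbolic $d$-manifolds are total spaces of orientable vector bundles over~$N$ \cite{Be2},
and that the hyperbolic $d$-manifolds with fundamental group~$\Ga$ fall into finitely many tangential homotopy types~\cite{Be3}.
In the pseudo-Riemannian analogue of the problem, the convex cocompact representations of~$\Ga$ fill whole components of the representation variety \cite{Ba,BK}, so they form finitely many components.
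Among convex cocompact hyperbolic $3$-manifolds, every group occurs for only finitely many homeomorphism types, see~\cite{CM}.

These results leave two questions open.
Do the convex cocompact hyperbolic $d$-manifolds with fundamental group~$\Ga$ fall into finitely many homeomorphism types?
Do the convex cocompact actions of~$\Ga$ on~$\HH^d$ form finitely many connected components?
We show that both answers are negative, in every dimension $d\ge5$.

Convex cocompact groups with knotted limit sets go back to Gromov, Lawson and Thurston~\cite{GLT}; for higher dimensions see~\cite{Be1,BHV}.
In those constructions the group is built to fit the knot.
To fit infinitely many knots into one group we use J\o rgensen's cyclic groups that converge to a parabolic group of rank two~\cite{Jo}.
Anderson and Canary~\cite{AC} used this kind of convergence to change the topology in algebraic limits of $3$-manifolds whose groups split.
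We also use Artin's spinning of knots~\cite{Ar}, the bending deformations of Johnson and Millson~\cite{JM},
and the method of Agol~\cite{Ag} and of Belolipetsky and Thomson~\cite{BT} for placing totally geodesic hypersurfaces close to each other.

\medskip
Our main tool attaches a convex cocompact representation of~$\Ga$ to a polygonal knot in a hyperbolic solid torus,
in such a way that the group of the knot can be read off from the end of the quotient manifold (Theorem~\ref{thm-end}).
One group~$\Ga$ serves for all polygons with given edge lengths and given thickness, in the following sense.

\medskip\noindent
{\bf Definition:}
A {\it marking\/} of period $\ell>0$ is a strictly increasing sequence $\bs=(s_j)_{j\in\Z}$ of real numbers such that $s_{j+m}=s_j+\ell$ for some $m\ge1$ and all~$j$.
A {\it polygon of type\/}~$\bs$ is a pair $(\ga,h)$ of a path $\ga:\R\to\HH^3$ and an orientation preserving isometry~$h$ of~$\HH^3$ such that
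\begin{enumerate}[1.]
\item
the restriction of~$\ga$ to each interval $[s_j,s_{j+1}]$, the $j$-th {\it edge}, is a geodesic of unit speed,
\item
$\ga(s+\ell)=h\ga(s)$ for all~$s$.
\end{enumerate}
The polygon is {\it $\de$-thick\/} if non-consecutive edges are at distance at least~$\de$ and consecutive edges meet at an angle of at least~$\de$.
(A straight vertex has angle~$\pi$.)
If the polygon is $\de$-thick for some $\de>0$ and $h$ is loxodromic, then $\ga$ projects to a knot in the open solid torus $\HH^3/\gen h$.
We write $E(\ga)$ for the complement of this knot.

\medskip\noindent
{\bf Definition:}
Let $G_d$ be the group of orientation preserving isometries of~$\HH^d$.
We write $\CC_d(\Ga)\subset\Hom(\Ga,G_d)$ for the set of faithful representations~$\rho$ with discrete and convex cocompact image, and we put $M_\rho=\HH^d/\rho(\Ga)$.

\medskip\noindent
Here are the main results.

\medskip\noindent
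{\bf Theorem:}
{\it Let $k\ge3$.
Every closed arithmetic hyperbolic $k$-manifold of simplest type has a finite cover $N=\HH^k/\Ga$ for which there are representations $\rho_1,\rho_2,\dots$ in $\CC_{k+2}(\Ga)$ with the following properties:
\begin{enumerate}[1)]
\item
The manifolds $M_{\rho_n}$, which are all homotopy equivalent to~$N$, have pairwise non-isomorphic fundamental groups at infinity.
No two of them are homeomorphic, or even properly homotopy equivalent.
\item
The representations $\rho_n$ lie in pairwise distinct components of $\CC_{k+2}(\Ga)$.
These components remain distinct modulo automorphisms of~$\Ga$ and conjugation by isometries.
\item
The sequence $\rho_n$ converges in $\Hom(\Ga,G_{k+2})$.
All its terms lie in the path component of $\Hom(\Ga,G_{k+2})$ that contains the inclusion $\Ga\subset G_k\subset G_{k+2}$.
\end{enumerate}}

\medskip
In section~\ref{sec-prelim} we recall facts about convex cocompact manifolds and their ends.
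In section~\ref{sec-polygons} we construct uniformly thick polygons of one type that represent infinitely many knots.
In section~\ref{sec-combs} we find a finite cover~$N$ with a closed geodesic that crosses totally geodesic hypersurfaces at the points of the marking.
In section~\ref{sec-bending} we bend~$N$ along these hypersurfaces so that the geodesic takes the shape of a given polygon, and we prove convex cocompactness.
In section~\ref{sec-components} we compute the fundamental group at infinity and use it to separate components.

\section{Convex cocompact manifolds and their ends}
\label{sec-prelim}

\subsection{Stability}

The following theorem is classical, see \cite[Section~I.2.5]{CEG} and~\cite{Iz}.

\begin{thm}
\label{thm-stability}
Let $\Ga$ be finitely generated and torsion-free.
The set $\CC_d(\Ga)$ is open in $\Hom(\Ga,G_d)$, and the homeomorphism type of~$M_\rho$ is constant on each of its connected components.
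\end{thm}

\subsection{The fundamental group at infinity}

\begin{mydef}
Let $Z$ be a closed subset of a complete Riemannian manifold.
A point $x\notin Z$ is {\it regular\/} for~$Z$ if some non-zero tangent vector at~$x$ makes an angle greater than $\pi/2$ with every shortest geodesic from~$x$ to~$Z$.
\end{mydef}

We use the isotopy lemma of Grove and Shiohama in the following form, see~\cite{Gr}.

\begin{thm}
\label{thm-isotopy}
Let $Z$ be a non-empty compact subset of a complete connected non-compact Riemannian manifold~$M$.
If every point of $M\setminus Z$ is regular for~$Z$, then there is a homeomorphism $M\setminus Z\to Y\times(0,\infty)$, with $Y$ compact, whose second coordinate is the distance to~$Z$.
\end{thm}

If $Y$ is connected, then $M$ has one end, and the {\it fundamental group at infinity\/} $\pi_1^\infty(M)$ is isomorphic to $\pi_1(Y)\cong\pi_1(M\setminus Z)$.
Its isomorphism class is an invariant of proper homotopy equivalence.

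\subsection{Local and global bilipschitz maps}

\begin{lem}
\label{lem-global}
For every $\la\ge1$ and every~$d$ there are constants $L_0,\mu,Q\ge1$ with the following property.
Let $\varphi$ be a $1$-Lipschitz map from a geodesic metric space to~$\HH^d$ such that $d(p,q)\le\la\, d(\varphi p,\varphi q)$ whenever $d(p,q)\le L_0$.
Then $d(p,q)\le\mu\, d(\varphi p,\varphi q)$ for all $p,q$, and the closed convex hull of the image of~$\varphi$ lies within distance~$Q$ of that image.
\end{lem}

\begin{proof}
The map~$\varphi$ takes geodesics to local quasi-geodesics.
By the local-to-global principle \cite[Chapter~3]{CDP} there are $L_1,\la_1,\varepsilon_1$, depending only on~$\la$, such that for $L_0\ge L_1$ we have
$d(\varphi p,\varphi q)\ge d(p,q)/\la_1-\varepsilon_1$ for all $p,q$.
If moreover $L_0\ge2\la_1\varepsilon_1$, then $\mu=\max(\la,2\la_1)$ has the required property.
By the stability of quasi-geodesics the image of~$\varphi$ is uniformly quasiconvex.
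The convex hull of a quasiconvex subset of~$\HH^d$ lies in a neighbourhood of that subset whose radius depends only on the constant of quasiconvexity and on~$d$.
\end{proof}

\section{Polygons and their spins}
\label{sec-polygons}

\subsection{Spinning}

From now on $k\ge3$ and $X=\HH^{k+2}$.
We use the hyperboloid model in $\R^{3,1}\oplus\R^{k-1}$ and identify $X$ with $\HH^3\times\R^{k-1}$ by
$$(y,w)\longmapsto\sqrt{1+|w|^2}\;y+w.$$
The group~$G_3$ acts on~$X$ through the first coordinate.
The {\it height\/}~$t$ of a point $x=(y,w)$ is its distance to $\HH^3=\HH^3\times0$, so that $\sinh t=|w|$.
For $t>0$ let $\partial_t$ be the gradient of the height. Its flow keeps $y$ fixed.

The {\it fibre\/} $F_y=y\times\R^{k-1}$ is a totally geodesic subspace of dimension $k-1$.
For a closed set $T\subset\HH^3$ and a point $y'\in\HH^3$ we have
\begin{equation}
\label{eq-dist}
\cosh d(x,T)=\cosh t\cdot\cosh d(y,T),\qquad
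\sinh d(x,F_{y'})=\cosh t\cdot\sinh d(y,y').
\end{equation}

We fix a geodesic $a\subset\HH^3$ and identify it with~$\R$ by arc length.
Then $a\times\R^{k-1}$ is a totally geodesic subspace of dimension~$k$, which we call~$\HH^k$.
The fibres $F_s$ with $s\in a$ are the hyperplanes of~$\HH^k$ orthogonal to~$a$.

\begin{mydef}
The {\it spin\/} of a path $\ga:\R\to\HH^3$ is the map $\hat\ga:\HH^k\to X$ given by $\hat\ga(s,w)=(\ga(s),w)$.
\end{mydef}

\begin{lem}
\label{lem-midpoint}
Let $\de>0$ and define $r$ by $\tanh r=1/\cosh(\de/2)$.
Let $x=(y,w)$ and $x'=(y',w')$ have heights $t$ and~$t'$, and assume that $d(y,y')\ge\de$.
Then the segment $[x,x']$ contains a point of height less than~$r$ whose first coordinate is the midpoint of $[y,y']$.
In particular $d(x,x')\ge t+t'-2r$.
\end{lem}

\begin{proof}
Let $y''$ be the midpoint. We have
$$\frac{x}{\cosh t}+\frac{x'}{\cosh t'}=2\cosh\bigl(d(y,y')/2\bigr)\,y''+w''\quad\text{with}\quad |w''|<2.$$
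A positive multiple of this vector lies on $[x,x']$. Its height~$t''$ satisfies $\tanh t''<1/\cosh(\de/2)$.
\end{proof}

\begin{mydef}
A {\it wedge map\/} of angle $\alpha\in(0,\pi]$ is a continuous map $\HH^k\to X$ that is isometric on each of the two half-spaces bounded by some hyperplane,
and for which the images of the half-spaces meet at the dihedral angle~$\alpha$.
\end{mydef}

Over two consecutive edges, the spin of a polygon agrees with a wedge map whose angle is the angle between the edges.

\begin{lem}
\label{lem-wedge}
A wedge map~$f$ of angle~$\alpha$ satisfies $d(fp,fq)\ge\sin(\alpha/2)\,d(p,q)$.
\end{lem}

\begin{proof}
We may assume that $[p,q]$ crosses the hyperplane at an interior point~$z$.
The unit vectors at~$z$ pointing to $p$ and~$q$ have opposite components along the hyperplane, and normal components of the same length~$\nu$.
The cosine of the angle between their images is $-(1-\nu^2)+\nu^2\cos\alpha\le\cos\alpha$.
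Comparison with a Euclidean triangle gives $d(fp,fq)\ge\sin(\alpha/2)\bigl(d(p,z)+d(z,q)\bigr)$.
\end{proof}

\subsection{Infinitely many knots of one type}

We need two results on $3$-manifolds.
The first combines a theorem of Myers~\cite{My} with Thurston's hyperbolisation theorem~\cite{Th2}.
The second is Thurston's Dehn filling theorem \cite[Chapters 5 and~6]{Th1}.

\begin{thm}
\label{thm-myers}
Every non-trivial free homotopy class of loops in $T^2\times\R$ contains a smooth knot whose complement has a complete hyperbolic metric of finite volume.
\end{thm}

\begin{thm}
\label{thm-filling}
Let $E$ be an orientable hyperbolic $3$-manifold of finite volume, and let $E_n$ be its Dehn fillings along pairwise distinct slopes on one cusp.
For large~$n$ the manifold~$E_n$ has a complete hyperbolic metric of finite volume.
These volumes are smaller than the volume of~$E$ and converge to it.
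\end{thm}

\begin{prop}
\label{prop-polygons}
Let $\cS\subset\R$ be a dense set that is invariant under translation by some $\ell_0>0$.
There are a marking~$\bs$ with values in~$\cS$ whose period is a multiple of~$\ell_0$, a number $\de\in(0,1]$,
and a convergent sequence of $\de$-thick polygons $(\ga_n,h_n)$ of type~$\bs$ with the following properties:
Every $h_n$ is loxodromic, and the manifolds $E(\ga_n)$ have complete hyperbolic metrics of finite and pairwise distinct volumes.
\end{prop}

\begin{proof}
We use the upper half-space model $\HH^3=\C\times\R_+$ with coordinates $(z,\tau)$.
Let $\Lambda=\Z+\Z\ii$ act by translations, let $h_\infty$ be the translation by~$1$, and put $V_\infty=\HH^3/\Lambda\cong T^2\times\R$.
Choose a knot $K\subset V_\infty$ in the class of~$h_\infty$ as in Theorem~\ref{thm-myers}.

\medskip\noindent
{\it The limit polygon.}
Let $\ell$ be a multiple of~$\ell_0$ that exceeds the length of~$K$.
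The maps $(z,\tau)\mapsto(z,u\tau)$ with $0<u\le1$ take~$K$ to isotopic knots~$K^u$, whose length tends to infinity as $u\to0$.
Choose $u_0$ such that $K^{u_0}$ is longer than~$\ell$.
Use a fine subdivision of~$K$ to inscribe geodesic polygons in all the knots $K^u$ with $u_0\le u\le1$.
If the subdivision is fine enough, these polygons are embedded and isotopic to~$K$, and their length is less than~$\ell$ for $u=1$ and greater than~$\ell$ for $u=u_0$.
Hence one of them has length exactly~$\ell$.

Lift this polygon to~$\HH^3$. Let $y_0,\dots,y_{m-1}$ and $y_m=h_\infty y_0$ be consecutive vertices of the lift.
We claim that the map
\begin{equation}
\label{eq-lengths}
(y_0,\dots,y_{m-1})\longmapsto\bigl(d(y_j,y_{j+1})\bigr)_{0\le j<m}
\end{equation}
is a submersion at this configuration.
Consider a linear relation between the differentials of the edge lengths, with coefficients~$\beta_j$, $j\in\Z/m\Z$.
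At the $j$-th vertex it gives $\beta_{j-1}v_j^-+\beta_jv_j^+=0$, where $v_j^\pm$ are the unit vectors along the two edges.
At a straight vertex we obtain $\beta_{j-1}=\beta_j$, and at any other vertex $\beta_{j-1}=\beta_j=0$.
Some vertex is not straight, because $h_\infty$ preserves no geodesic.
Thus all $\beta_j$ vanish, which proves the claim.

Since $\cS$ is dense, a small perturbation of the vertices gives a polygon $(\ga_\infty,h_\infty)$ whose type~$\bs$ has period~$\ell$ and values in~$\cS$.
We take the perturbation so small that $\ga_\infty$ projects to a knot $K_\infty\subset V_\infty$ isotopic to~$K$, and that the map~\eqref{eq-lengths} is still a submersion.

\medskip\noindent
{\it The solid tori.}
For $n\ge1$ put $\omega_n=2\pi\ii/(n-\ii)$. Define a homomorphism $\theta_n:\C\to G_3$ by
$$\theta_n(\zeta)(z,\tau)=\Bigl(e^{\omega_n\zeta}z+\frac{e^{\omega_n\zeta}-1}{\omega_n},\;|e^{\omega_n\zeta}|\,\tau\Bigr).$$
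Its kernel is $(n-\ii)\Z$. Hence $\theta_n(\Lambda)$ is the infinite cyclic group generated by $h_n=\theta_n(1)$.
This element is loxodromic because $\omega_n$ has non-zero real part, and $h_n\to h_\infty$.

The map $\Psi_n(z,\tau)=\theta_n(z)(0,\tau)$ induces a diffeomorphism from $\bigl(\C/(n-\ii)\Z\bigr)\times\R_+$ onto the complement of the axis of~$h_n$.
It therefore induces a diffeomorphism from~$V_\infty$ onto the complement of the core geodesic in $V_n=\HH^3/\gen{h_n}$.
This exhibits~$V_n$ as the Dehn filling of the end $\tau\to\infty$ of~$V_\infty$ along the slope $n-\ii$.
The maps~$\Psi_n$ converge smoothly on compact sets to the identity.
Hence the metrics pulled back from~$V_n$ converge smoothly on compact sets to the metric of~$V_\infty$.

\medskip\noindent
{\it The polygons.}
Apply the implicit function theorem to~\eqref{eq-lengths}, with the isometry as a parameter.
For large~$n$ we obtain polygons $(\ga_n,h_n)$ of type~$\bs$ that converge to $(\ga_\infty,h_\infty)$.
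Let $K_n\subset V_n$ be the projection of~$\ga_n$.
The curves $\Psi_n^{-1}(K_n)$ converge to~$K_\infty$, and the convergence is~$C^1$ on every edge.
So for large~$n$ they are embedded and isotopic to~$K_\infty$, and $E(\ga_n)$ is the Dehn filling of $V_\infty\setminus K_\infty$ along the slope $n-\ii$.
By Theorem~\ref{thm-filling} we may pass to a subsequence for which these manifolds are hyperbolic and have pairwise distinct volumes.

It remains to check thickness.
The angles of~$\ga_n$ converge to those of~$\ga_\infty$, which are positive.
The injectivity radius of~$V_n$ along~$K_n$ is bounded below independently of~$n$.
Let $\varepsilon>0$ be smaller than this bound and than every edge length.
As $K_\infty$ is embedded, there is $\de\in(0,\varepsilon)$ such that, for large~$n$, any two points of~$K_n$ at distance less than~$\de$ are joined by an arc of~$K_n$ of length less than~$\varepsilon$.
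Lifting this arc shows that any two points of~$\ga_n$ at distance less than~$\de$ are joined by an arc of~$\ga_n$ of length less than~$\varepsilon$.
Such points cannot lie on non-consecutive edges.
We decrease~$\de$ so that it is at most~$1$ and at most every angle, and we discard finitely many~$n$.
\end{proof}

\section{Combs in arithmetic manifolds}
\label{sec-combs}

\subsection{Arithmetic lattices of simplest type}
\label{subsec-arith}

Let $\F$ be a totally real number field with ring of integers~$\mathcal O$.
Let $q$ be an anisotropic quadratic form over~$\F$ that has signature $(k,1)$ at one real place and is positive definite at the others.
An example is $x_1^2+\dots+x_k^2-\sqrt2\,x_0^2$.
The groups commensurable with $\SO(q,\mathcal O)$ act cocompactly on~$\HH^k$.
The manifolds among their quotients are the closed arithmetic manifolds {\it of simplest type}.
Since we are free to pass to a finite cover, we start with a torsion-free subgroup $\Ga_0\subset G_k$ of finite index in $\SO(q,\mathcal O)$.

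A totally geodesic subspace defined over~$\F$ has a cocompact stabiliser in~$\Ga_0$, see~\cite{Mi}.
We also need the following theorem of Bergeron, Haglund and Wise~\cite{BHW}.

\begin{thm}
\label{thm-separable}
Every convex cocompact subgroup of~$\Ga_0$, including the trivial one, is an intersection of subgroups of finite index.
\end{thm}

Choose a plane of signature $(1,1)$ defined over~$\F$.
We may assume that the corresponding geodesic is~$a$.
The special orthogonal group of the plane has infinitely many integral points.
Extend them by the identity on the orthogonal complement.
A subgroup of finite index then lies in~$\Ga_0$.
Thus $\Ga_0$ contains a translation along~$a$ without rotational part, of some length $\ell_0>0$.
The set~$\cS$ of those $s\in a$ for which the hyperplane~$F_s$ is defined over~$\F$ is dense, and it is invariant under this translation.

We extend the action of~$G_k$ to~$X$ by the identity on the orthogonal complement of $\R^{k,1}$.
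Translations along~$a$ without rotational part then belong to~$G_3$.

\subsection{Choice of constants}
\label{subsec-constants}

For the rest of the paper we fix a marking~$\bs$ with values in~$\cS$ whose period~$\ell$ is a multiple of~$\ell_0$.
We also fix $\de\in(0,1]$ with $s_{j+1}-s_j\ge\de$ for all~$j$.
This inequality holds automatically if there is a $\de$-thick polygon of type~$\bs$.
Let $c\in\Ga_0$ be the translation by~$\ell$ along~$a$, and put $W_j=F_{s_j}$.
Then $cW_j=W_{j+m}$.

Let $r$ be as in Lemma~\ref{lem-midpoint} and put
$$\la=\max\bigl(2+2r/\de,\;1/\sin(\de/2)\bigr).$$
Let $L_0,\mu,Q$ be given by Lemma~\ref{lem-global} for this~$\la$ and $d=k+2$. Put
$$L=L_0+2\mu Q,\qquad R=r+L+1,\qquad D=2R+4L.$$
These constants depend only on $\de$ and~$k$.

\begin{mydef}
The {\it comb\/}~$\cC\subset\HH^k$ is the union of the geodesic~$a$ and the hyperplanes $W_j$, $j\in\Z$. We call these its {\it members}.
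\end{mydef}

\begin{lem}
\label{lem-comb}
Any two points $p,q\in\cC$ are joined by a path in~$\cC$ of length at most $\la\,d(p,q)$.
\end{lem}

\begin{proof}
This is clear if the points lie on one member.
Otherwise write $p=(s,w)$ and $q=(s',w')$, with heights $t$ and~$t'$.
The comb contains a path from~$p$ to~$q$ of length $t+|s-s'|+t'$, and $|s-s'|\le d(p,q)$.
If $t'=0$ then $t\le d(p,q)$, so the length is at most $2d(p,q)$. The case $t=0$ is the same.
If both heights are positive then $d(p,q)\ge|s-s'|\ge\de$.
By Lemma~\ref{lem-midpoint} the length is at most $2d(p,q)+2r\le\la\,d(p,q)$.
\end{proof}

\subsection{A finite cover with isolated combs}

Given a subgroup $\Ga\subset\Ga_0$, we call the $\Ga$-translates of~$a$ {\it axes\/} and the $\Ga$-translates of the~$W_j$ {\it walls}.
The next proposition is an instance of virtual amalgamation, compare \cite{Ag,BC,BT}.

\begin{prop}
\label{prop-cover}
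There is a subgroup $\Ga\subset\Ga_0$ of finite index with the following properties:
\begin{enumerate}[1)]
\item
The stabiliser of~$a$ in~$\Ga$ is $\gen c$.
The walls $W_0,\dots,W_{m-1}$ lie in distinct $\Ga$-orbits, and the stabiliser of each wall preserves each of its sides.
\item
Any two distinct elements of the family of axes and walls that are at distance at most~$D$ are the images of two members of~$\cC$ under one element of~$\Ga$.
\end{enumerate}
\end{prop}

\begin{proof}
For $0\le j<m$ choose a subgroup~$A_j$ of finite index in the stabiliser of~$W_j$ in~$\Ga_0$ that preserves each side of~$W_j$.
By residual finiteness we can arrange that every non-trivial element of~$A_j$ moves the point $s_j\in a$ by more than~$\mu D$.
Attach the closed manifolds $W_j/A_j$ to the circle $a/\gen c$ at the images of the points~$s_j$.
The resulting compact space has fundamental group $\gen c*A_0*\dots*A_{m-1}$.

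Let $\cT$ be its universal cover, with the path metric.
It is a tree-like union of lines and hyperplanes, which we call pieces. Every attaching point lies on one line and one hyperplane.
There is a natural $1$-Lipschitz map $\iota:\cT\to\HH^k$, equivariant with respect to the obvious homomorphism from the fundamental group to~$\Ga_0$.
A line together with the hyperplanes attached to it is a convex subset of~$\cT$.
The map~$\iota$ identifies it with a translate of~$\cC$, equipped with its path metric.

Distinct attaching points on one hyperplane are more than $\mu D$ apart.
Hence a geodesic of~$\cT$ of length at most $\mu D$ lies in one such copy of~$\cC$.
For the same reason, two pieces at distance at most $\mu D$ are members of one copy of~$\cC$.
Since $\mu D\ge L_0$, Lemmas~\ref{lem-comb} and~\ref{lem-global} show that $\iota$ is a $\mu$-bilipschitz embedding.
Thus the fundamental group maps isomorphically onto a convex cocompact subgroup $H\subset\Ga_0$.
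Moreover, two pieces whose images are at distance at most~$D$ are members of one copy of~$\cC$.

The group~$H$ acts cocompactly on $\iota(\cT)$.
Therefore the elements $g\in\Ga_0$ with $d\bigl(g\iota(\cT),\iota(\cT)\bigr)\le D$ form finitely many double cosets of~$H$.
By Theorem~\ref{thm-separable} there is a subgroup $\Ga\supset H$ of finite index in~$\Ga_0$ that avoids all these double cosets except~$H$ itself.
Then distinct $\Ga$-translates of $\iota(\cT)$ are more than~$D$ apart, and the stabiliser of $\iota(\cT)$ in~$\Ga$ is~$H$.
Both assertions now follow from the corresponding properties of the action of~$H$ on~$\cT$.
\end{proof}

We fix this group~$\Ga$ and put $N=\HH^k/\Ga$.

\begin{cor}
\label{cor-cover}
\leavevmode
\begin{enumerate}[(a)]
\item
Distinct walls are at distance at least~$\de$.
\item
The closed $(R+2L)$-neighbourhoods of distinct axes are disjoint. The only walls that meet the closed $(R+2L)$-neighbourhood of~$a$ are the~$W_j$.
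\item
A closed ball of radius~$L$ in~$\HH^k$ whose centre is at distance more than $R+L$ from every axis meets at most one wall.
\end{enumerate}
\end{cor}

\begin{proof}
Parts (a) and~(b) follow directly from Proposition~\ref{prop-cover}.
Suppose that a ball as in~(c) meets two walls, in points $p$ and~$q$.
After applying an element of~$\Ga$, these walls are members of~$\cC$.
Both points have height greater than~$R$.
Lemma~\ref{lem-midpoint} gives $d(p,q)\ge2(R-r)>2L$, which is impossible.
\end{proof}

\section{Bending along polygons}
\label{sec-bending}

In this section $(\ga,h)$ is any $\de$-thick polygon of type~$\bs$ with $h$ loxodromic.

\subsection{The representation attached to a polygon}
\label{subsec-rep}

We co-orient the walls $W_j$ by the positive direction of~$a$.
By Proposition~\ref{prop-cover} this extends to a $\Ga$-invariant co-orientation of all walls.
For a wall~$W$ let $\nu_W\subset\R^{k+2,1}$ be the orthogonal complement of its linear span.
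This is a Euclidean space of dimension~$3$, on which the stabiliser of~$W$ in~$\Ga$ acts trivially.
We regard $\SO(\nu_W)$ as a group of isometries of~$X$ that fix~$W$ pointwise. It commutes with the stabiliser of~$W$.

For $0\le j<m$ choose $g_j\in G_3$ with $g_j(s)=\ga(s)$ for $s\in[s_j,s_{j+1}]\subset a$.
Extend this to all $j\in\Z$ by the rule $g_{j+m}=hg_jc^{-1}$.
The element $b_j=g_{j-1}^{-1}g_j$ of~$G_3$ fixes the point~$s_j$, so it belongs to $\SO(\nu_{W_j})$.
We have $b_{j+m}=cb_jc^{-1}$.
Hence the formula $b_{gW_j}=gb_jg^{-1}$ for $g\in\Ga$ attaches a well-defined rotation $b_W\in\SO(\nu_W)$ to every wall~$W$.

The walls cut~$\HH^k$ into closed convex {\it chambers}, and the adjacency graph of the chambers is a tree.
Let $P_0$ be the chamber that contains $[s_0,s_1]$.
There are unique elements $g_P\in G_{k+2}$ such that $g_{P_0}=g_0$ and
$$g_{P'}=g_P\,b_W$$
whenever $P$ and~$P'$ are the chambers on the negative and on the positive side of a wall~$W$.
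For $g\in\Ga$ the element
$$\rho(g)=g_{gP}\;g\;g_P^{-1}$$
does not change when $P$ is replaced by an adjacent chamber.
So it is independent of~$P$, and $\rho:\Ga\to G_{k+2}$ is a homomorphism.
Let $f:\HH^k\to X$ be the map that agrees with~$g_P$ on each chamber~$P$.
It is continuous and $\rho$-equivariant.

\begin{mydef}
We call $\rho$ the {\it representation attached to the polygon\/} $(\ga,h)$ and to the chosen elements~$g_j$.
\end{mydef}

We record three properties.
First, $\rho(c)=g_mcg_0^{-1}=h$.
Second, $f=\hat\ga$ on the closed $(R+2L)$-neighbourhood of~$a$, by Corollary~\ref{cor-cover}(b).
Third, on a ball as in Corollary~\ref{cor-cover}(c) the map~$f$ agrees with a wedge map of angle at least~$\de$.

The construction makes sense for arbitrary $g_0\in G_3$ and arbitrary rotations $b_j\in\SO(\nu_{W_j})$, $0\le j<m$, and it is continuous in these data.
They range over a connected manifold, and the trivial choice gives the inclusion of~$\Ga$. We obtain:

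\begin{lem}
\label{lem-path}
The representation~$\rho$ is joined to the inclusion $\Ga\subset G_{k+2}$ by a path in $\Hom(\Ga,G_{k+2})$.
\end{lem}

\subsection{Convex cocompactness}

The bilipschitz constant of~$f$ is not bounded in terms of~$\de$, because distant parts of~$\ga$ may pass close to each other.
We correct this by adding short cuts.

Let $T\subset\HH^3$ be a closed metric tube around the axis of~$h$ that contains the $1$-neighbourhood of~$\ga$.
Let $B\subset X$ be the closed $R$-neighbourhood of~$T$.
It is convex, and $\gen h$ acts cocompactly on it.
By~\eqref{eq-dist}, a point of $\hat\ga(\HH^k)$ lies in~$B$ if and only if its height is at most~$R$.

\begin{mydef}
Glue~$B$ to~$\HH^k$ along the closed $R$-neighbourhood of~$a$, by means of the embedding~$\hat\ga$.
Glue further copies of~$B$ along the other axes in a $\Ga$-equivariant way.
We call these copies {\it blocks}, and we denote the resulting space, with its path metric, by~$\cZ$.
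\end{mydef}

The group~$\Ga$ acts freely, properly and cocompactly on the geodesic space~$\cZ$.
The map~$f$ and the inclusion $B\subset X$ extend to a $\rho$-equivariant $1$-Lipschitz map $\bar f:\cZ\to X$.

For $0\le u\le2L$ let $\cZ(u)\subset\cZ$ be the union of~$B$ and the closed $(R+u)$-neighbourhood of~$a$ in~$\HH^k$.
A path that starts in $\cZ(L)$ and leaves $\cZ(2L)$ must cross the region $R+L\le t\le R+2L$ of~$\HH^k$, and this region meets no block.
So for every $z\in\cZ$ one of the following holds:
\begin{enumerate}[(I)]
\item
Some $\Ga$-translate of~$z$ lies in $\cZ(L)$, and the closed $L$-ball around this translate lies in $\cZ(2L)$.
\item
The closed $L$-ball around~$z$ is a ball in~$\HH^k$ as in Corollary~\ref{cor-cover}(c).
On this ball $\bar f$ agrees with a wedge map of angle at least~$\de$.
\end{enumerate}

\begin{prop}
\label{prop-embedding}
The map~$\bar f$ is a $\mu$-bilipschitz embedding.
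The closed convex hull of $Z=\bar f(\cZ)$ lies within distance~$Q$ of~$Z$.
In particular $\rho\in\CC_{k+2}(\Ga)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem-global} it suffices to prove
\begin{equation}
\label{eq-local}
d_\cZ(p,q)\le\la\,d(\bar fp,\bar fq)
\end{equation}
when $d_\cZ(p,q)\le L$.
If $p$ is as in~(II), this follows from Lemma~\ref{lem-wedge}.
So we may assume that $p,q\in\cZ(2L)$.
If neither point is in~$B$ and their images lie over equal or consecutive edges of~$\ga$, then we again apply Lemma~\ref{lem-wedge}.

In all remaining cases the segment $[\bar fp,\bar fq]$ meets~$B$.
Indeed, either one of its ends lies in~$B$, or its ends lie over points of~$\ga$ at distance at least~$\de$.
In the second case Lemma~\ref{lem-midpoint} gives a point of the segment of height less than~$r$ over the convex set~$T$, and this point is in~$B$.
It follows that
$$d(\bar fp,B)+d(\bar fq,B)\le d(\bar fp,\bar fq).$$
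The shortest path to~$B$ from a point of $\hat\ga(\HH^k)\setminus B$ runs down a fibre.
So the shortest paths from $\bar fp$ and~$\bar fq$ to~$B$ come from paths in~$\cZ$.
Their end points are joined in~$B$ by a segment of length at most $d(\bar fp,\bar fq)$, because the nearest point projection to~$B$ is $1$-Lipschitz.
Thus $d_\cZ(p,q)\le2\,d(\bar fp,\bar fq)$, which proves~\eqref{eq-local}.

Since $\bar f$ is an equivariant bilipschitz embedding, $\rho$ is faithful and discrete.
The group $\rho(\Ga)$ acts cocompactly on~$Z$, and hence on the closed convex hull of~$Z$.
\end{proof}

\subsection{Absence of critical points}

\begin{prop}
\label{prop-regular}
Every point $x\in X\setminus Z$ is regular for~$Z$.
\end{prop}

\begin{proof}
If $d(x,Z)>Q$, then $x$ lies outside the closed convex hull of~$Z$.
The gradient of the distance to this hull makes an angle greater than $\pi/2$ with the direction to every point of the hull.

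Assume that $d(x,Z)\le Q$, and let $\bar f(z)$ be a point of~$Z$ nearest to~$x$.
Any other nearest point $\bar f(z')$ satisfies $d_\cZ(z,z')\le2\mu Q<L$.
So all nearest points come from the open $L$-ball around~$z$.

Consider case~(I), where we may assume that this ball lies in $\cZ(2L)$.
If $x$ has height~$0$, then all its nearest points lie in~$B$, since the other points of $\bar f(\cZ(2L))$ have height greater than $R>Q$.
As $B$ is convex, the nearest point is unique and $x$ is regular.

Suppose that $x$ has positive height, and let $x'=(y',w')$ be a nearest point.
If $x'\in B$, then $x'$ is the point of~$B$ nearest to~$x$.
If $x'\notin B$, then $Z$ contains a neighbourhood of~$x'$ in the fibre~$F_{y'}$.
In that case $x'$ minimises the distance to~$x$ on~$F_{y'}$ locally, and therefore globally. In particular $x\notin F_{y'}$.
By~\eqref{eq-dist} the distance to~$B$, respectively to~$F_{y'}$, has positive derivative at~$x$ in the direction~$\partial_t$.
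Hence $\partial_t$ makes an angle greater than $\pi/2$ with the segment $[x,x']$.
This holds for every nearest point, so $x$ is regular.

In case~(II) the image of the ball is an open subset of the image of a wedge map.
The $3$-dimensional totally geodesic subspaces orthogonal to the ridge of the wedge are pairwise disjoint. Choose one that does not contain~$x$.
After an isometry of~$X$ it becomes~$\HH^3$, the wedge becomes a union of fibres, and $x$ has positive height.
The argument for $x'\notin B$ then applies to every nearest point.
\end{proof}

\section{Components of the deformation space}
\label{sec-components}

\subsection{The end of the quotient manifold}

We keep the notation of section~\ref{sec-bending} and put $M=M_\rho$ and $E=E(\ga)$.
Let $\bar N$, $\bar B$ and $\bar Z=\bar N\cup\bar B$ be the images in~$M$ of $f(\HH^k)$, $B$ and~$Z$.
By Proposition~\ref{prop-embedding} they are compact, $\bar N$ is a copy of~$N$, and $\bar B$ is a copy of $B/\gen h$.

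Let $B_\eta$ be the open $\eta$-neighbourhood of~$B$, and let $\bar B_\eta$ be its image in~$M$.
Write $\Sigma=\hat\ga(\HH^k)=\ga(\R)\times\R^{k-1}$.
For small $\eta>0$, Proposition~\ref{prop-embedding} shows that $\bar B_\eta=B_\eta/\gen h$, and that $B_\eta\cap f(\HH^k)=B_\eta\cap\Sigma$.

\begin{lem}
\label{lem-block}
For small~$\eta$ the spaces $\bar B_\eta\setminus\bar Z$ and $\bar B_\eta\setminus\bar N$ are connected, and the maps
$$\bar B_\eta\setminus\bar Z\longrightarrow\bar B_\eta\setminus\bar N\longrightarrow E$$
given by inclusion and by the first coordinate induce isomorphisms of fundamental groups.
\end{lem}

\begin{proof}
The set $X\setminus T$ is foliated by the geodesic rays normal to~$T$, and $\Sigma\setminus T$ is a union of such rays.
Moving points along the rays shows that the inclusions
$$B_\eta\setminus\Sigma\subset X\setminus\Sigma\qquad\text{and}\qquad B_\eta\setminus(B\cup\Sigma)\subset X\setminus(T\cup\Sigma)$$
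are $\gen h$-equivariant homotopy equivalences.
The quotient of $X\setminus\Sigma$ by $\gen h$ is $E\times\R^{k-1}$. This proves the claim about the second map.

Put $E'=(\HH^3\setminus T)/\gen h$, which is a non-empty connected open subset of~$E$.
The quotient of $X\setminus(T\cup\Sigma)$ is the union of the open sets
$$E\times(\R^{k-1}\setminus0)\qquad\text{and}\qquad E'\times\R^{k-1}.$$
They meet in $E'\times(\R^{k-1}\setminus0)$. All three sets are connected because $k\ge3$.
By van Kampen's theorem the fundamental group of the union is the quotient of $\pi_1(E)\times\pi_1(\R^{k-1}\setminus0)$ by its second factor.
This proves the claim about the composition.
\end{proof}

Let $N_\eta$ be the open $\eta$-neighbourhood of~$N$ in the undeformed manifold $X/\Ga$.
It is homeomorphic to the product of~$N$ and an open disc.

\begin{lem}
\label{lem-tubular}
For small~$\eta$ the map~$f$ extends to an equivariant map~$\si$ on the $\eta$-neighbourhood of~$\HH^k$ in~$X$ with the following properties:
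\begin{enumerate}[1)]
\item
The map~$\si$ induces an open embedding $N_\eta\to M$.
\item
At the points $(y,w)$ of height less than $R+1$ we have $\si(y,w)=(\si_0(y),w)$, where $\si_0$ is the restriction of~$\si$ to~$\HH^3$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ be a wall and let $n\in\nu_W$ be its positive unit normal in $\R^{k,1}$.
Since the angles of~$\ga$ are positive, $b_Wn\ne-n$.
So there is a homeomorphism~$\psi_W$ of the unit sphere of~$\nu_W$ that is the identity near~$-n$ and agrees with~$b_W$ near~$n$.
Extend it to~$\nu_W$ by positive homogeneity, and extend it further by the identity on the linear span of~$W$.
We obtain a homeomorphism~$\psi_W$ of~$X$ that commutes with the stabiliser of~$W$.
We choose these maps $\Ga$-equivariantly.

Let $x$ be within distance~$\eta$ of~$\HH^k$.
If $d(x,W)<\de/3$ for some wall~$W$, put $\si(x)=g_P\psi_W(x)$, where $P$ is the chamber on the negative side of~$W$.
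Otherwise put $\si(x)=g_P(x)$, where $P$ is the chamber that contains the point of~$\HH^k$ nearest to~$x$.
If $\eta$ is small and $d(x,W)\ge\de/4$, then the component of~$x$ in~$\nu_W$ has direction close to~$\pm n$.
Hence the two formulas agree for $\de/4\le d(x,W)<\de/3$.
Thus $\si$ is an equivariant local homeomorphism that extends~$f$.

The induced map $N_\eta\to M$ is injective on the compact set~$N$, so it is injective for small~$\eta$.
At heights less than $R+1$ only the maps $g_j$ and $g_{j-1}\psi_{W_j}$ occur.
They act on the first coordinate alone, and the direction of the component of $(y,w)$ in $\nu_{W_j}$ does not depend on~$w$.
This gives the second property.
\end{proof}

\begin{thm}
\label{thm-end}
Let $(\ga,h)$ be a $\de$-thick polygon of type~$\bs$ such that $h$ is loxodromic and $E(\ga)$ has a complete hyperbolic metric of finite volume.
Let $\rho$ be a representation attached to it.
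Then $\rho\in\CC_{k+2}(\Ga)$, the manifold~$M_\rho$ has one end, and
$$\pi_1^\infty(M_\rho)\cong(\Ga\times\Z)*_{\Z^2}\pi_1\bigl(E(\ga)\bigr).$$
The amalgamation identifies $\gen c\times\Z$ with a peripheral subgroup of the knot.
\end{thm}

\begin{proof}
The first assertion is Proposition~\ref{prop-embedding}.
Regard $N_\eta$ as a subset of~$M$ by means of~$\si$.
The sets $U_\eta=N_\eta\cup\bar B_\eta$, for small~$\eta$, form a neighbourhood basis of~$\bar Z$.

We first compute the fundamental group of
$$U_\eta\setminus\bar N=(N_\eta\setminus\bar N)\cup(\bar B_\eta\setminus\bar N).$$
The first set has fundamental group $\Ga\times\Z$. The second has fundamental group $\pi_1(E)$ by Lemma~\ref{lem-block}.
For small~$\eta$ the set $N_\eta\cap\bar B_\eta$ comes from points of height less than $R+1$, and $\si_0$ takes values in~$T$.
By Lemma~\ref{lem-tubular} and~\eqref{eq-dist}, the intersection of our two sets is therefore the quotient by~$\gen c$ of
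$$\bigl\{(y,w)\;:\;0<\cosh t\cdot\sinh d(y,a)<\sinh\eta,\quad t<R+\eta\bigr\}.$$
Shrinking~$w$ to~$0$ retracts this quotient onto the punctured $\eta$-neighbourhood of the core of $\HH^3/\gen c$.
So its fundamental group is $\gen c\times\Z$, included in $\Ga\times\Z$ in the standard way.
The map~$\si_0$ takes this punctured neighbourhood to a punctured tubular neighbourhood of the knot, which is $\pi_1$-injective in the hyperbolic manifold~$E$.
By van Kampen's theorem $\pi_1(U_\eta\setminus\bar N)$ is the amalgam in the statement.
The computation also shows that the inclusions $U_{\eta'}\setminus\bar N\subset U_\eta\setminus\bar N$ induce isomorphisms.

Next, $U_\eta\setminus\bar N$ is the union of the open sets $U_\eta\setminus\bar Z$ and $\bar B_\eta\setminus\bar N$, which meet in $\bar B_\eta\setminus\bar Z$.
By Lemma~\ref{lem-block} and van Kampen's theorem, $U_\eta\setminus\bar Z$ is connected, and its inclusion in $U_\eta\setminus\bar N$ induces an isomorphism of fundamental groups.
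Hence the inclusions $U_{\eta'}\setminus\bar Z\subset U_\eta\setminus\bar Z$ induce isomorphisms as well.

Finally, Proposition~\ref{prop-regular} and Theorem~\ref{thm-isotopy} give $M\setminus\bar Z\cong Y\times(0,\infty)$.
So for every open metric neighbourhood~$O$ of~$\bar Z$ the inclusion $O\setminus\bar Z\subset M\setminus\bar Z$ is a homotopy equivalence.
Choose $O$ and~$\eta'$ with $U_{\eta'}\subset O\subset U_\eta$, and consider the inclusions
$$U_{\eta'}\setminus\bar Z\;\longrightarrow\;O\setminus\bar Z\;\longrightarrow\;U_\eta\setminus\bar Z\;\longrightarrow\;M\setminus\bar Z.$$
The composition of the first two maps and the composition of the last two maps induce isomorphisms on $\pi_0$ and~$\pi_1$. Hence so does each of the three maps.
Thus $Y$ is connected and $\pi_1^\infty(M)\cong\pi_1(U_\eta\setminus\bar Z)$.
\end{proof}

\subsection{Recovering the knot group}

\begin{lem}
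\label{lem-recover}
Let $E_1$ and~$E_2$ be orientable non-compact hyperbolic $3$-manifolds of finite volume.
Let $\Pi_i=(\Ga\times\Z)*_{\Z^2}\pi_1(E_i)$ be amalgamated products.
If $\Pi_1\cong\Pi_2$, then $E_1$ and~$E_2$ have the same volume.
\end{lem}

\begin{proof}
Put $H_i=\pi_1(E_i)$.
Any action of~$H_i$ on a tree, without inversions and with abelian edge stabilisers, fixes a vertex.
Otherwise, by \cite[Proposition~2.3.1]{CS}, the compact core of~$E_i$ would contain an incompressible surface that is not boundary parallel and has abelian fundamental group.
Hyperbolicity excludes such a surface.

Moreover, $H_i$ does not embed in $\Ga\times\Z$.
Since $H_i$ has trivial centre, such an embedding would project to an embedding in~$\Ga$.
But $H_i$ contains~$\Z^2$ and $\Ga$ does not.

Let $\varphi:\Pi_1\to\Pi_2$ be an isomorphism.
Apply the two observations to the Bass--Serre trees.
We find that $\varphi(H_1)$ lies in a conjugate of~$H_2$, and that $\varphi^{-1}(H_2)$ lies in a conjugate of~$H_1$.
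After composing~$\varphi$ with an inner automorphism we have
$$H_1\subset\varphi^{-1}(H_2)\subset xH_1x^{-1}$$
for some $x\in\Pi_1$.
The group~$H_1$ is not abelian, so it fixes only one vertex of the tree of~$\Pi_1$.
Hence $x\in H_1$, and both inclusions are equalities.
Thus $H_1\cong H_2$, and the volumes agree by Mostow--Prasad rigidity~\cite{Pr}.
\end{proof}

\subsection{Infinitely many components}

We can now prove the result announced in the introduction.

\begin{thm}
\label{thm-main}
Let $k\ge3$.
Every closed arithmetic hyperbolic $k$-manifold of simplest type has a finite cover $N=\HH^k/\Ga$ for which there is a sequence $\rho_n\in\CC_{k+2}(\Ga)$ with the following properties:
\begin{enumerate}[1)]
\item
The manifolds $M_{\rho_n}$ are homotopy equivalent to~$N$, and the groups $\pi_1^\infty(M_{\rho_n})$ are pairwise non-isomorphic.
No two of these manifolds are properly homotopy equivalent.
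\item
The representations~$\rho_n$ lie in pairwise distinct components of $\CC_{k+2}(\Ga)$, even modulo automorphisms of~$\Ga$ and conjugation by isometries.
\item
The sequence~$\rho_n$ converges, and it lies in the path component of the inclusion of~$\Ga$ in $\Hom(\Ga,G_{k+2})$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $\Ga_0$, $\ell_0$ and~$\cS$ as in section~\ref{subsec-arith}.
Proposition~\ref{prop-polygons} gives a marking~$\bs$, a number~$\de$, and polygons $(\ga_n,h_n)$.
Proposition~\ref{prop-cover} gives a group~$\Ga$.
It is chosen in terms of $\bs$ and~$\de$ alone, so it is the same for all~$n$.
Let $\rho_n$ be a representation attached to $(\ga_n,h_n)$.
Since the polygons converge, we can choose the elements $g_0,\dots,g_{m-1}$ of section~\ref{subsec-rep} so that they converge as well.
Then the sequence~$\rho_n$ converges, and Lemma~\ref{lem-path} completes the proof of the third property.

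By Theorem~\ref{thm-end} we have $\rho_n\in\CC_{k+2}(\Ga)$.
The manifolds $M_{\rho_n}$ and~$N$ are aspherical with isomorphic fundamental groups, so they are homotopy equivalent.
The manifolds $E(\ga_n)$ have pairwise distinct volumes.
Hence Theorem~\ref{thm-end} and Lemma~\ref{lem-recover} give the first property.

Automorphisms of~$\Ga$ and conjugation do not change the homeomorphism type of~$M_\rho$.
So the second property follows from the first and Theorem~\ref{thm-stability}.
\end{proof}

\begin{rem}
{\bf Conformal boundaries:}
The manifold $M_{\rho_n}$ is the interior of a compact manifold whose boundary is the quotient of the domain of discontinuity of $\rho_n(\Ga)$ in~$S^{k+1}$.
These boundaries are closed conformally flat $(k+1)$-manifolds.
Their holonomy groups are all isomorphic to~$\Ga$, but their fundamental groups are pairwise non-isomorphic.
In particular, no two of the actions~$\rho_n$ on~$S^{k+1}$ are topologically conjugate.
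\end{rem}

\begin{rem}
{\bf Comparison with the finiteness theorems:}
By Lemma~\ref{lem-tubular}, every $M_{\rho_n}$ contains an open subset homeomorphic to $N\times\R^2$ whose inclusion is a homotopy equivalence.
So the manifolds cannot be told apart by a neighbourhood of their spine.
They show that tangential homotopy type cannot be replaced by homeomorphism type in the theorem of~\cite{Be3}, even for convex cocompact manifolds of constant curvature with the fundamental group of a closed hyperbolic manifold.
\end{rem}

\begin{rem}
{\bf Other codimensions:}
For manifolds of dimension~$d$ the same construction uses polygons in $\HH^{d-k+1}$, and knots in solid tori occur only for $d=k+2$.
We do not determine whether $\CC_d(\Ga)$ can have infinitely many components for $d=k+1$ or for $d\ge k+3$.
\end{rem}

\end{document}
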